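\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Mod}{\mathop{\mathrm{Mod}}\nolimits}
\newcommand{\Stab}{\mathop{\mathrm{Stab}}\nolimits}
\newcommand{\Hom}{\mathop{\mathrm{Hom}}\nolimits}
\newcommand{\Teich}{\mathrm{Teich}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\cur}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\kk}{\Bbbk}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{quest}[theorem]{Question}

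\numberwithin{equation}{section}

\title{On the homology of Johnson kernel below the top degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Johnson kernel~$\K_g$ is the subgroup of the Torelli group~$\I_g$ generated by the separating Dehn twists. Its cohomological dimension is $2g-3$, and Gaifullin showed that $H_{2g-3}(\K_g)$ contains a free $\Z[\I_g/\K_g]$-module of infinite rank. For every $g\ge3$ we find all degrees in which the homology of~$\K_g$ contains a nonzero free $\Z[\I_g/\K_g]$-module: they are $2g-4$ and $2g-3$. In particular, $H_{2g-4}(\K_g)$ is not finitely generated, and $\K_3$ is not finitely presented. The new classes are detected by the hyperelliptic locus. We also prove that $H_k(\K_g)$ is a finitely generated abelian group for $k\le g-2$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $\Sigma_g$ is a closed oriented surface of genus $g\ge3$, $\Mod_g$ is its mapping class group, and $H=H_1(\Sigma_g)$. Homology is integral unless other coefficients are shown, and $T_\gamma$ is the left Dehn twist about a curve~$\gamma$. The \textit{Torelli group}~$\I_g$ is the kernel of $\Mod_g\twoheadrightarrow\Sp(2g,\Z)$. Johnson~\cite{Joh80} constructed a $\Mod_g$-equivariant surjection onto a free abelian group,
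$$
\tau\colon\I_g\twoheadrightarrow U=\wedge^3H/(H\wedge\Omega),
$$
where $\Omega\in\wedge^2H$ is the symplectic element. Its kernel~$\K_g$, the \textit{Johnson kernel}, is generated by the twists about separating curves~\cite{Joh85}. The group $\G=\Mod_g/\K_g$ is an extension of~$\Sp(2g,\Z)$ by~$U$, and it acts on~$H_*(\K_g)$. Thus each $H_k(\K_g)$ is a module over the Laurent polynomial ring~$\Z[U]$.

We are interested in the degrees~$k$ for which $H_k(\K_g)$ is finitely generated. The closest earlier results are the following.
\begin{itemize}
\item Dimca and Papadima~\cite{DiPa13} proved that $H_1(\K_g,\Q)$ is finite-dimensional for $g\ge4$. The group~$\K_g$ itself is finitely generated for $g\ge12$ by Ershov and He~\cite{ErHe18}, and for $g\ge4$ by Church, Ershov, and Putman~\cite{CEP22}. Gaifullin~\cite{Gai25} proved that $H_1(\K_3)$ is finitely generated.
\item Bestvina, Bux, and Margalit~\cite{BBM10} proved that $\K_g$ has cohomological dimension $2g-3$.
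\item Gaifullin~\cite{Gai19} found a free $\Z[U]$-module of infinite rank in $H_{2g-3}(\K_g)$. Spiridonov~\cite{Spi21} determined the subgroup of $H_{2g-3}(\K_g)$ spanned by abelian cycles of separating twists. Minahan~\cite{Min23a} showed that $H_{2g-3}$ is infinitely generated for the deeper terms of the Johnson filtration as well.
\item For the Torelli group, Gaifullin proved that $H_k(\I_g)$ is finitely generated for $k\le g-2$~\cite{Gai26a}, and that so is $H_2(\I_3)$~\cite{Gai26b}.
\end{itemize}
As far as we know, finite generation of $H_k(\K_g)$ had not been decided for any pair $(g,k)$ with $2\le k\le 2g-4$. Our first result is that infinite generation begins before the top degree.

\begin{theorem}\label{theorem_main}
The vector space $H_{2g-4}(\K_g,\Q)$ is infinite-dimensional. More generally, so is $H_{2g-4}(G,\Q)$ for every subgroup $G\subseteq\I_g$ of infinite index that contains~$\K_g$. In particular, $\K_3$ is not finitely presented.
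\end{theorem}

For a field~$\kk$, let $\kk(U)$ be the field of fractions of~$\kk[U]$. It is an $\I_g$-module via~$\tau$. The largest rank of a free $\Z[U]$-submodule of $H_k(\K_g)$ is
$$
r_k=\dim_{\Q(U)}H_k(\K_g)\otimes_{\Z[U]}\Q(U).
$$
The theorem of~\cite{Gai19} says that $r_{2g-3}=\infty$. We determine exactly how far down free submodules persist. Put
$$
m_g=\frac{|\Sp(2g,\Z/2)|}{(2g+2)!},\qquad\text{so that }m_3=36.
$$

\begin{theorem}\label{theorem_rank}
We have $r_{2g-4}\ge m_g$, and $r_k=0$ for $k\le 2g-5$. Hence $H_k(\K_g)$ contains a nonzero free $\Z[U]$-module if and only if $k=2g-4$ or $k=2g-3$.
\end{theorem}

In low degrees we obtain finite generation.

\begin{theorem}\label{theorem_fg}
If $k\le g-2$, then $H_k(\K_g)$ is a finitely generated abelian group.
\end{theorem}

By the Hochschild--Serre spectral sequence, Theorem~\ref{theorem_fg} implies the same statement for every group between $\K_g$ and~$\I_g$. For~$\I_g$ itself this is the result of~\cite{Gai26a}.

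We now describe how the classes of degree $2g-4$ are detected. The hyperelliptic involutions form one conjugacy class in~$\Mod_g$ and act by~$-1$ on $H$ and on~$U$. Their fixed sets in the Teichm\"uller space~$\Teich_g$ form a locally finite family of disjoint connected complex submanifolds of codimension $g-2$. The image of their union in the aspherical manifold $X=\Teich_g/\K_g$ is a closed complex submanifold~$\CH$. Its set of components~$\E$ is the set of $\K_g$-conjugacy classes of hyperelliptic involutions. Intersection with~$\CH$ gives a $\G$-equivariant homomorphism
$$
\Xi\colon H_{2g-4}(\K_g)\longrightarrow H_{2g-4}(X,X\setminus\CH)\cong H_0(\CH)=\Z[\E].
$$

Fix a hyperelliptic involution~$\iota$, with class $e_0\in\E$. If $e\in\E$ is the class of~$\iota'$, put $\eta(e)=\tau(\iota'\iota)\in U$. The equivariance of~$\tau$ gives
\begin{equation}\label{eq_eta}
\begin{aligned}
\eta(\varphi e)&=\varphi\cdot\eta(e)+\eta(\varphi e_0)&&\text{for }\varphi\in\Mod_g,\\
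\eta(\varphi e)&=\eta(e)+2\tau(\varphi)&&\text{for }\varphi\in\I_g.
\end{aligned}
\end{equation}
In particular, $U$ acts freely on~$\E$. By a theorem of A'Campo~\cite{ACa79}, the image in~$\Sp(2g,\Z)$ of the centralizer of~$\iota$ is the full preimage of a symmetric group $S_{2g+2}\subset\Sp(2g,\Z/2)$. Therefore $\Z[\E]$ is a free $\Z[U]$-module of rank~$m_g$, and the level~$2$ subgroup of~$\Mod_g$ acts trivially on~$\E/U$.

\begin{theorem}\label{theorem_Xi}
The cokernel of\/~$\Xi$ is a torsion $\Z[U]$-module.
\end{theorem}

In the opposite direction, we prove a vanishing theorem in every characteristic.

\begin{theorem}\label{theorem_vanish}
For every field~$\kk$ and every $k\le2g-5$, we have $H_k\bigl(\I_g,\kk(U)\bigr)=0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{theorem_rank}]
By Theorem~\ref{theorem_Xi}, the map $\Xi\otimes\Q(U)$ is a surjection onto a vector space of dimension~$m_g$. Hence $r_{2g-4}\ge m_g$. Shapiro's lemma and the exactness of localization give
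\begin{equation}\label{eq_Shapiro}
H_k\bigl(\I_g,\kk(U)\bigr)\cong H_k(\K_g,\kk)\otimes_{\kk[U]}\kk(U).
\end{equation}
So Theorem~\ref{theorem_vanish} yields $r_k=0$ for $k\le2g-5$. The degrees $k\ge2g-3$ are covered by~\cite{Gai19} and~\cite{BBM10}.
\end{proof}

This already gives Theorem~\ref{theorem_main} for $G=\K_g$. The general case is treated in Section~\ref{section_fg}.

Theorem~\ref{theorem_Xi} is proved in Section~\ref{section_hyper} by degenerating to nodal curves and applying the generic vanishing theorem of Gabber and Loeser. (In genus~$3$, the hyperelliptic locus was used earlier by Hain~\cite{Hai02} to study the homology of~$\I_3$.) The proof of Theorem~\ref{theorem_vanish} occupies Sections~\ref{section_braid} and~\ref{section_cycles}. The complex of cycles of~\cite{BBM10} reduces it to a statement on pure braid groups, which we prove by counting eigenvalues in Heisenberg representations. Theorem~\ref{theorem_fg} combines Theorem~\ref{theorem_vanish} with two borrowed ideas. The first is Gaifullin's use of the complex of homologous curves together with bounded generation~\cite{Gai26a}. The second, due to Dimca and Papadima~\cite{DiPa13}, is to exploit the $\Sp(2g,\Z)$-invariance of the support of a $\Z[U]$-module.

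For $g=3$ finite generation is now decided in every degree. For $g\ge4$ we do not decide it in the degrees $g-1\le k\le 2g-5$. There, Theorem~\ref{theorem_vanish} and Lemma~\ref{lem_support} show only that finite generation over~$\Z$ is equivalent to finite generation over~$\Z[U]$.

\begin{quest}
Is $H_k(\K_g)$ finitely generated for all $k\le2g-5$? Is $r_{2g-4}$ equal to~$m_g$?
\end{quest}

We shall use two standard facts about~$\tau$. First, let $\beta,\beta'$ be a bounding pair, and let $u_i,v_i$ be a symplectic basis of a maximal unimodular subgroup in the homology of one of its sides. Then, by~\cite{Joh80},
\begin{equation}\label{eq_BP}
\tau\bigl(T_\beta T_{\beta'}^{-1}\bigr)=\pm[\beta]\wedge\sum_i u_i\wedge v_i\ne0.
\end{equation}
Second, if $L\subset H$ is isotropic, then $\wedge^3L\to U$ is injective. Indeed, the contraction $\wedge^3H\to H$ kills~$\wedge^3L$ and takes $x\wedge\Omega$ to $(g-1)x$.

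\section{Hyperelliptic locus and homomorphism $\Xi$}\label{section_hyper}

In this section we prove Theorem~\ref{theorem_Xi}, using a family of curves in which the hyperelliptic locus is given by linear equations. Put $h=g-1$ and $n=2h-2=2g-4$.

Let $Y$ be the variety of tuples $z=(z_1^+,z_1^-,\ldots,z_h^+,z_h^-)$ of distinct complex numbers with $z_1^{\pm}=\pm1$. It is the moduli space of spheres with $2h+1$ marked points, the last one being~$\infty$, and its complex dimension is~$n$. Put $s_i=z_i^++z_i^-$, so that $s_1=0$, and
$$
Z=\{z\in Y\mid s_2=\cdots=s_h=0\}.
$$
This is a connected closed submanifold of real codimension~$n$. For $i\ne j$, put
$$
x_{ij}=\frac{z_i^+-z_j^+}{z_j^--z_i^-}\,,\qquad y_{ij}=\frac{z_i^+-z_j^-}{z_j^+-z_i^-}\,.
$$
Then $x_{ji}=x_{ij}$ and $y_{ji}=y_{ij}^{-1}$. The functions with $i<j$ define a morphism
$$
f\colon Y\to\bT=(\C^*)^{h(h-1)}.
$$

\begin{lem}\label{lem_injective}
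The morphism~$f$ contracts $Z$ to a point and is injective on $Y\setminus Z$.
\end{lem}

\begin{proof}
Each of the equalities $x_{ij}=1$ and $y_{ij}=1$ is equivalent to $s_i=s_j$. This gives the first claim, and shows that $f(z)$ determines which of the numbers~$s_i$ coincide. Further,
$$
z_j^++x_{ij}z_j^-=z_i^++x_{ij}z_i^-,\qquad y_{ij}z_j^++z_j^-=z_i^++y_{ij}z_i^-.
$$
As a linear system for~$z_j^{\pm}$, this has determinant
$$
1-x_{ij}y_{ij}=\frac{(z_i^+-z_i^-)(s_j-s_i)}{(z_j^--z_i^-)(z_j^+-z_i^-)}\,.
$$
So $f(z)$ and $z_i^{\pm}$ determine $z_j^{\pm}$ whenever $s_i\ne s_j$. If $z\notin Z$, we first recover from $z_1^\pm$ the pairs $z_j^\pm$ with $s_j\ne0$, and then recover from any one of these the remaining pairs.
\end{proof}

For a character $\rho\colon H_1(\bT)\to\C^*$, we write $\C_\rho$ for the corresponding rank one local system and for its pullbacks.

\begin{propos}\label{propos_generic}
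Let $Y'\to Y$ be a finite covering, and let $Z'$ be the preimage of~$Z$. There is a character~$\rho$ such that $H_q(Y',\C_\rho)=0$ for $q<n$ and the intersection homomorphism $H_n(Y',\C_\rho)\to H_0(Z',\C_\rho)$ is surjective.
\end{propos}

\begin{proof}
We use the generic vanishing theorem (\cite{GaLo96}; see \cite[Theorem~4.3]{LMW19} for the complex setting): if $\mathcal P$ is a perverse sheaf on~$\bT$, then $H^i(\bT,\mathcal P\otimes\C_\rho)=0$ for all $i\ne0$ and all $\rho$ in a nonempty Zariski open set.

The variety $V=Y'\setminus Z'$ is smooth of dimension~$n$, and the induced morphism $f'\colon V\to\bT$ has finite fibres by Lemma~\ref{lem_injective}. The direct image under a quasi-finite morphism is left exact for the perverse $t$-structure~\cite[2.2.5]{BBD82}. Hence the perverse cohomology sheaves of $Rf'_*\C[n]$ vanish in negative degrees. Applying generic vanishing to the finitely many nonzero ones, we get $H^q(V,\C_\rho)=0$ for $q<n$ and generic~$\rho$. Dually, $H_q(V,\C_\rho)=0$ for $q<n$ and generic~$\rho$. Both claims now follow from the Gysin sequence
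$$
H_q(V,\C_\rho)\to H_q(Y',\C_\rho)\to H_{q-n}(Z',\C_\rho)\to H_{q-1}(V,\C_\rho).\qedhere
$$
\end{proof}

Next we construct a family of curves over~$Y$. Take the sphere with coordinate~$u$ and the elliptic curve $\C/(\Z+\lambda\Z)$ with coordinate~$w$. Identifying $z_i^+$ with~$z_i^-$ for each~$i$, and $u=\infty$ with $w=0$, we get a stable curve of genus~$g$. For small $t=(t_0,\ldots,t_h)$, open its nodes by the plumbing relations
$$
u^{-1}w=t_0,\qquad (u-z_i^+)(u'-z_i^-)=t_i,
$$
where, in the second relation, $u$ is near~$z_i^+$ and $u'$ is near~$z_i^-$. Denote the result by $C(z,\lambda,t)$. Near each point $(z,\lambda,0)$ this is a Kuranishi family; see~\cite[Chapter~XI]{ACG11} for this fact and for the properties of such families used below.

\begin{lem}\label{lem_family}
In a neighbourhood of any point $(z^0,\lambda^0,0)$, a smooth curve $C(z,\lambda,t)$ is hyperelliptic if and only if $z\in Z$.
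\end{lem}

\begin{proof}
The substitution $(u,w)\mapsto(-u,-w)$ gives an isomorphism $C(z,\lambda,t)\cong C(z^*,\lambda,t)$, where $(z^*)_i^{\pm}=-z_i^{\mp}$. We have $z^*=z$ exactly when $z\in Z$. In that case we obtain an involution with $2g+2$ fixed points: the point $u=0$, three points on the elliptic part, and two points on each of the $h$ nonseparating necks. So the curve is hyperelliptic.

Conversely, the hyperelliptic involution of a nearby smooth fibre is induced by an automorphism~$\sigma$ of the central fibre, acting on the whole family. After shrinking the base we may assume that the fixed locus of~$\sigma$ in it is connected. Hence $\sigma$ acts by~$-1$ on the sections of the dualizing sheaf of the central fibre, that is, on $dw$ and on all the forms $d\log\frac{u-z_i^+}{u-z_i^-}$. It also fixes the point $u=\infty$. Therefore $\sigma$ is the substitution above and $z^0\in Z$. Then $\sigma$ acts on the base by $(z,\lambda,t)\mapsto(z^*,\lambda,t)$, and so $z\in Z$.
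\end{proof}

Fix~$\lambda$ and set $t_0=\cdots=t_h=\epsilon(z)$. Here $\epsilon$ is a smooth positive function on~$Y$, so small that we stay in the neighbourhoods from Lemma~\ref{lem_family}. We obtain a smooth family of Riemann surfaces over~$Y$. Since $(z,\lambda,t)$ are local coordinates on~$\Teich_g$, the classifying map of this family is transverse to the hyperelliptic locus. The preimage of this locus is~$Z$, with its complex coorientation.

Take the base point $z_j^{\pm}=\pm\exp\bigl(\pi\sqrt{-1}\,(j-1)/h\bigr)$, which lies in~$Z$. Identify the fibre over it with~$\Sigma_g$ so that its involution becomes~$\iota$, and let $\mu\colon\pi_1(Y)\to\Mod_g$ be the monodromy. Let $\alpha_i$ be the core of the $i$th neck, oriented as a positive loop around~$z_i^+$. Let $\delta$ be the core of the separating neck, and $\Sigma'$ its side of genus~$h$. Extend the classes $a_i=[\alpha_i]$ to a symplectic basis $a_1,b_1,\ldots,a_h,b_h$ of~$H_1(\Sigma')$. Put $L=\langle a_1,\ldots,a_h\rangle$, and let $U_0$ be the image of~$\wedge^3L$ in~$U$.

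\begin{lem}\label{lem_monodromy}
The image of~$\pi_1(Y)$ in~$\G$ is nilpotent. There is an injective homomorphism $\ell\colon H_1(\bT)\to U/U_0$ such that
\begin{equation}\label{eq_ell}
\eta\bigl(\mu(\gamma)e_0\bigr)\equiv \ell(f_*\gamma)\pmod{U_0}\qquad\text{for all }\gamma\in\pi_1(Y).
\end{equation}
\end{lem}

\begin{proof}
For two of the $2h$ points, $p$ and~$q$, let $\beta_{p,q}$ be the boundary of a neighbourhood of the chord $[p,q]$. The group $\pi_1(Y)$ is generated by the standard pure braids~$A_{p,q}$. Up to twists about $\alpha_1,\ldots,\alpha_h,\delta$, which commute with~$\iota$, we have $\mu(A_{p,q})=T_{\beta_{p,q}}^{\pm1}$, with a sign independent of $p$ and~$q$. All these twists act trivially on $L$ and on~$H/L$. So $\pi_1(Y)$ has abelian image in $\Sp(2g,\Z)$ and acts unipotently on~$U$. This proves the first claim.

We have $\iota(\beta_{p,q})=\beta_{-p,-q}$, and hence
$$
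\eta\bigl(\mu(A_{p,q})e_0\bigr)=\pm\tau\bigl(T_{\beta_{p,q}}T_{\beta_{-p,-q}}^{-1}\bigr).
$$
Both this element and $f_*A_{p,q}$ vanish if $q=-p$, and both change sign when $(p,q)$ is replaced by $(-p,-q)$. It remains to consider $p=z_i^+$ and $q=z_j^{\pm}$ with $i<j$. The corresponding classes $f_*A_{p,q}$ form the standard basis of~$H_1(\bT)$. The curves $\beta_{p,q}$ and $\beta_{-p,-q}$ form a bounding pair of class $a_i\pm a_j$. They cobound a subsurface of genus~$1$, made of two pairs of pants glued along $\alpha_i$ and~$\alpha_j$. Its homology contains a symplectic pair $a_i,b$ with $b\equiv b_i\mp b_j\pmod L$. By~\eqref{eq_BP}, the element $\eta(\mu(A_{p,q})e_0)$ is congruent modulo~$U_0$, up to sign, to
$$
a_i\wedge a_j\wedge(b_i\mp b_j).
$$
These $h(h-1)$ elements are linearly independent in~$U/U_0$, since $\wedge^3H_1(\Sigma')$ embeds in~$U$. We thus obtain an injective~$\ell$ for which \eqref{eq_ell} holds on the generators. The group $\pi_1(Y)$ acts trivially on the image of~$\ell$, so \eqref{eq_ell} holds for all~$\gamma$ by~\eqref{eq_eta}.
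\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_Xi}]
Let $\widetilde Y\to Y'\to Y$ be the coverings corresponding to the preimages under~$\mu$ of~$\K_g$ and of the level~$2$ subgroup, respectively. Let $\widetilde Z$ and~$Z'$ be the preimages of~$Z$. The deck group~$N$ of $\widetilde Y\to Y'$ is finitely generated and nilpotent. Let $\phi\colon\widetilde Y\to X$ be the classifying map. By transversality, $\Xi\circ\phi_*$ is the composite
\begin{equation}\label{eq_composite}
H_n(\widetilde Y)\longrightarrow H_0(\widetilde Z)\xrightarrow{\ \phi_*\ }\Z[\E],
\end{equation}
where the first arrow is the intersection with~$\widetilde Z$. Since $Z$ is connected, the images in~$\E$ of the components of~$\widetilde Z$ are exactly the elements $\mu(\gamma)e_0$. Let $J\subseteq\E/U$ be the set of their orbits, and $\E_J\subseteq\E$ the union of these orbits.

Choose~$\rho$ as in Proposition~\ref{propos_generic}. Since $\ell$ is injective and $\C^*$ is divisible, there is a character $\chi$ of~$U/U_0$ with $\chi\circ\ell=\rho$. By~\eqref{eq_ell},
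\begin{equation}\label{eq_chi}
\rho(f_*\gamma)=\chi\bigl(\eta(\mu(\gamma)e_0)\bigr).
\end{equation}
In particular, $\rho\circ f_*$ is trivial on~$\pi_1(\widetilde Y)$ and defines a character of~$N$. So there is a spectral sequence
$$
E^2_{p,q}=H_p\bigl(N,H_q(\widetilde Y)\otimes\C_\rho\bigr)\Longrightarrow H_{p+q}(Y',\C_\rho).
$$
The coefficient modules here are Noetherian over~$\C[N]$, because this ring is Noetherian and $Y'$ has the homotopy type of a finite complex. A theorem of Dwyer and Robinson~\cite{Dwy75}, \cite{Rob76} says that if $N$ is nilpotent and $A$ is a Noetherian $\C[N]$-module with $H_0(N,A)=0$, then $H_p(N,A)=0$ for all~$p$. If the rows below the $q$th one vanish, then $E^2_{0,q}=H_q(Y',\C_\rho)$. By induction, all rows with $q<n$ vanish, and $H_n(\widetilde Y,\C)$ surjects onto $H_n(Y',\C_\rho)$. Hence it surjects onto $H_0(Z',\C_\rho)$.

Define a linear map
$$
\Psi\colon\C[\E_J]\to\C[J],\qquad\Psi(e)=\chi(\eta(e))\,[e].
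$$
The level~$2$ subgroup acts trivially on~$\E/U$. Together with~\eqref{eq_chi}, this shows that the surjection $\Psi\circ\phi_*\colon H_0(\widetilde Z,\C)\to\C[J]$ factors through $H_0(Z',\C_\rho)=\C_\rho\otimes_{\C[N]}H_0(\widetilde Z,\C)$. By~\eqref{eq_composite}, there are $|J|$ elements of $\mathop{\mathrm{im}}\Xi\cap\Z[\E_J]$ whose images under~$\Psi$ form a basis of~$\C[J]$.

Write these elements in a basis of the free $\Z[U]$-module $\Z[\E_J]$, and let $d\in\Z[U]$ be the determinant of the resulting square matrix. By~\eqref{eq_eta}, $\Psi(\theta e)=\chi(\theta)^2\Psi(e)$ for $\theta\in U$. So $d$ does not vanish at the character~$\chi^2$, and $d\ne0$. By Cramer's rule, $de_0\in\mathop{\mathrm{im}}\Xi$. Since $\Xi$ is equivariant and $\G$ is transitive on~$\E$, the theorem follows.
\end{proof}

\section{Pure braid groups and Heisenberg representations}\label{section_braid}

This section contains the genus zero statement behind Theorem~\ref{theorem_vanish}, namely Proposition~\ref{propos_planar}. The field~$\kk$ is assumed here to be algebraically closed.

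Let $I$ be a finite set with $|I|\ge3$, let $S_I$ be a sphere with punctures indexed by~$I$, and let $P_I$ be its pure mapping class group. The group $E_I=H_1(S_I)$ is generated by the classes~$e_i$ of loops around the punctures, subject to $\sum e_i=0$. We write $T_{ij}$ for the twist about any curve enclosing just the punctures $i$ and~$j$. Its class in~$H_1(P_I)$ depends only on $\{i,j\}$, and these classes generate~$H_1(P_I)$. If $\overline S_I$ is the corresponding compact surface, then $\Mod(\overline S_I)\cong P_I\times\Z^I$, so the two groups have the same commutator subgroup.

The following lemma is a well-known description of Milnor's triple linking numbers.

\begin{lem}\label{lem_kappa}
There is a unique conjugation-invariant homomorphism $\kappa\colon[P_I,P_I]\to\wedge^3E_I$ such that, for distinct indices,
\begin{equation}\label{eq_kappa}
\kappa\bigl([T_{ij},T_{ik}]\bigr)=e_i\wedge e_j\wedge e_k,\qquad\kappa\bigl([T_{ij},T_{kl}]\bigr)=0.
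\end{equation}
For any orientation preserving embedding $\overline S_I\subset\Sigma_g$, the group $[P_I,P_I]$ maps to~$\I_g$. On this group, $\tau$ is the composite of~$\kappa$ with the natural map $\wedge^3E_I\to U$, up to a universal sign.
\end{lem}

\begin{proof}
Consider an embedding. The group $\Mod(\overline S_I)$ is generated by the central boundary twists and by the twists associated with chords, the holes being placed in convex position. These act on~$H$ by commuting transvections that fix the image of~$E_I$. So commutators lie in~$\I_g$, and the image of~$\wedge^3E_I$ in~$\G$ commutes with the image of $\Mod(\overline S_I)$.

Chords $ij$ and $ik$ give a simply intersecting pair. The value of~$\tau$ on its commutator is the image of $e_i\wedge e_j\wedge e_k$, up to a universal sign; see~\cite[Proposition~6.4]{Chu14} and~\cite[Proposition~3.7]{Gai25}. Disjoint chords give commuting twists. For crossing chords $ik$ and $jl$, the twist $T_{ik}$ commutes with the conjugate of~$T_{jl}$ by a suitable one of~$T_{jk}^{\pm1}$. In the image of $\Mod(\overline S_I)$ in~$\G$, this conjugate differs from~$T_{jl}$ by a central element. Thus the image is nilpotent of class at most~$2$, with commutators given by~\eqref{eq_kappa}.

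For $|I|\ge4$, the embedding of~$\overline S_I$ in its double now yields~$\kappa$, since in that case $\wedge^3E_I$ embeds in~$U$. For $|I|=3$ the group~$P_I$ is trivial. Uniqueness holds because $\kappa([\varphi,\psi])$ is bilinear in the classes of $\varphi$ and~$\psi$ in~$H_1(P_I)$.
\end{proof}

By~\eqref{eq_kappa}, $\kappa$ is surjective and compatible with forgetting punctures.

Now suppose that $I$ is partitioned into \textit{blocks}, each with at least two elements. Let $L$ be the quotient of~$E_I$ by the sums of the~$e_i$ over the blocks, and let $a_i\in L$ be the image of~$e_i$. Then $L$ is free abelian of rank at least~$2$, and every~$a_i$ is nonzero. We keep the notation~$\kappa$ for the induced map to~$\wedge^3L$. Put
$$
c(I)=\begin{cases}|I|-4&\text{if every block has two elements,}\\ |I|-3&\text{otherwise.}\end{cases}
$$
Let $\F$ be a field and $\zeta\colon\wedge^3L\to\F^*$ a character. An $\F[P_I]$-module is called a \textit{$\zeta$-module} if each $\varphi\in[P_I,P_I]$ acts on it by the scalar $\zeta(\kappa(\varphi))$.

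\begin{propos}\label{propos_planar}
There is a nonzero $\Delta\in\kk[\wedge^3L]$ with the following property. If\/ $\F\supseteq\kk$ and $\zeta\colon\wedge^3L\to\F^*$ satisfies $\Delta(\zeta)\ne0$, then $H_q(P_I,A)=0$ for all $q<c(I)$ and all $\zeta$-modules~$A$, of any dimension.
\end{propos}

We need three elementary remarks. In the first two, $\Gamma$ is a finitely generated group, and we consider $\kk[\Gamma]$-modules on which $[\Gamma,\Gamma]$ acts through a given conjugation-invariant character of finite order.
\begin{enumerate}
\item[(a)] These are the modules over a twisted group algebra of~$H_1(\Gamma)$, which is finite over a finitely generated central subalgebra. So nonzero modules exist, and each nonzero finitely generated one has a finite-dimensional irreducible quotient.
\item[(b)] If $V$ and $W$ are nonzero finite-dimensional modules and $V$ is irreducible, then $V$ is a quotient of $B\otimes W$ for some one-dimensional representation~$B$ of~$\Gamma$. Indeed, $\Gamma$ acts on $\Hom(W,V)$ through~$H_1(\Gamma)$, so it has an eigenvector there.
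\item[(c)] Let $u,v$ be automorphisms of a nonzero finite-dimensional space~$V$ whose commutator is a scalar of order~$r$. Then each generalized eigenspace of~$u$ has dimension at most $(\dim V)/r$, since $v$ permutes these spaces in orbits of length~$r$. In particular, $\dim V\ge r$.
\end{enumerate}

The main step concerns two points moving on a punctured sphere~$S$ with punctures $1,\ldots,k$, where $k\ge3$. Let $\pi=\pi_1(S)$, let $G$ be the fundamental group of the space of pairs $(p,p')$ of distinct points of~$S$, and let $\pr,\pr'\colon G\to\pi$ be the two projections. For a $\pi$-module~$V$, we write $V\boxtimes V^*$ for the space $V\otimes V^*$ on which $G$ acts through $(\pr,\pr')$.

\begin{lem}\label{lem_pair}
Let $b\ge1$, and let $V$ be a finite-dimensional irreducible $\kk[\pi]$-module. Suppose that for each puncture, the commutator of a loop around it with some element of~$\pi$ acts on~$V$ by a scalar of order greater than~$3b$. Then
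$$
H_0\bigl(G,B\otimes(V\boxtimes V^*)\bigr)=H_1\bigl(G,B\otimes(V\boxtimes V^*)\bigr)=0
$$
for every $\kk[G]$-module~$B$ of dimension at most~$b$.
\end{lem}

\begin{proof}
Put $D=\dim V$. By~(c), the generalized eigenspaces in~$V^*$ of a loop around a puncture have dimension less than $D/(3b)$. In particular, $D>b$.

Let $\Pi=\ker\pr=\pi_1(S\setminus\{p\},p')$. Let $A=B\otimes V^*$, with $G$ acting on~$V^*$ through~$\pr'$. Since $V^*$ is irreducible over~$\Pi$ and $D>b$, we have $H_0(\Pi,A)=0$. By the Hochschild--Serre spectral sequence, the group~$H_0$ in the lemma vanishes, and the group~$H_1$ equals $H_0(\pi,V\otimes Q)$, where $Q=H_1(\Pi,A)$. Assume that it is nonzero. Then there is a surjection of $G$-modules
$$
\lambda\colon Q\twoheadrightarrow V^*,
$$
where now $G$ acts on~$V^*$ through~$\pr$.

Join $p$ to the punctures by arcs $c_1,\ldots,c_k$ that meet only at~$p$ and avoid~$p'$. Their complement is a disc. So $\Pi$ has a free basis $y_1,\ldots,y_k$ in which $y_j$ crosses $c_j$ once and misses the other arcs; it is a loop around the $j$th puncture. In this basis,
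$$
Q=\Bigl\{(v_1,\ldots,v_k)\in A^k\Bigm|\sum_j(y_j-1)v_j=0\Bigr\}.
$$
The subspace $Q_i=\{v_i=0\}$ of~$Q$ is $H_1(\Pi_i,A)$, where $\Pi_i=\langle y_j\mid j\ne i\rangle$.

Let $\gamma_i\in G$ move~$p$ around the $i$th puncture within a neighbourhood of~$c_i$. It centralizes~$\Pi_i$, so it acts on~$Q_i$ through its action on the coefficients~$A$. Since $\pr'(\gamma_i)=1$, it has at most $b$ distinct eigenvalues on~$A$, and hence on~$Q_i$. On the other hand, $\pr(\gamma_i)$ is a loop around a puncture. Therefore
$$
\dim\lambda(Q_i)<b\cdot\frac D{3b}=\frac D3\,.
$$

Finally, consider the map $Q\to A/(y_3-1)A$ that takes $v$ to the class of $(y_1-1)v_1$. Its kernel lies in $Q_1+Q_2$. Indeed, if $(y_1-1)v_1=(y_3-1)w$, then $v'=(v_1,0,-w,0,\ldots,0)$ lies in~$Q_2$ and $v-v'$ lies in~$Q_1$. The generalized eigenspace of~$y_3$ in $B\otimes V^*$ with eigenvalue~$1$ has dimension less than $b\cdot D/(3b)$. So $Q_1+Q_2$ has codimension less than~$D/3$ in~$Q$. Altogether $\dim\lambda(Q)<D$, a contradiction.
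\end{proof}

\begin{lem}\label{lem_special}
Let $b\ge1$ and $0\ne\Delta\in\kk[\wedge^3L]$. Then there are a character $\zeta\colon\wedge^3L\to\kk^*$ of finite order with $\Delta(\zeta)\ne0$ and a nonzero finite-dimensional $\zeta$-module~$W$ such that
$$
H_q(P_I,B\otimes W)=0
$$
for all $q<c(I)$ and all\/ $\kk[P_I]$-modules~$B$ of dimension at most~$b$.
\end{lem}

\begin{proof}
We use induction on~$|I|$. If $c(I)=0$, then $\wedge^3L=0$ and we take $W=\kk$. Let $c(I)>0$. If there is a two-element block $\{p,p'\}$, remove it and put $d=2$. Otherwise remove any one element~$p$ and put $d=1$. The remaining set~$I'$ has at least three elements, its blocks have at least two elements each, and $c(I')=c(I)-d$. Its lattice is $L'=L/\langle a_p\rangle$. This lattice has rank at least~$2$, and each $a_i$ with $i\in I'$ is nonzero in it. So for each $i\in I'$ there is $j\in I'$ with $a_p\wedge a_i\wedge a_j\ne0$.

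Characters of finite order are Zariski dense. So we can choose a character~$\zeta_1$ of~$\wedge^3L$ of finite order such that $\Delta(\zeta_1)\ne0$ and $\zeta_1(a_p\wedge a_i\wedge a_j)$ has order greater than~$3b$ whenever $a_p\wedge a_i\wedge a_j\ne0$. By~(a), there is a nonzero finite-dimensional $\zeta_1$-module~$W_1$. Let $G=\ker(P_I\to P_{I'})$. We claim that
\begin{equation}\label{eq_fibre}
H_q(G,B\otimes W_1)=0\qquad\text{for }q<d\text{ and }\dim B\le b.
\end{equation}

The group~$G$ contains the twists~$T_{pi}$. By~\eqref{eq_kappa} and~(c), every composition factor of~$W_1$ over~$G$ has dimension greater than~$b$. This gives~\eqref{eq_fibre} for $q=0$, and settles the case $d=1$.

If $d=2$, then $G$ is the group from Lemma~\ref{lem_pair} for $S=S_{I'}$. The formula $(e_i,e_j)\mapsto\zeta_1(a_p\wedge a_i\wedge a_j)$ defines an alternating pairing on~$H_1(\pi)=E_{I'}$. Since $\pi$ is free, (a) provides a finite-dimensional irreducible $\pi$-module~$V$ on which commutators act through this pairing. Then $V\boxtimes V^*$ is irreducible over~$G$. The group~$G$ is generated by twists of the forms $T_{pi}$, $T_{p'i}$, and~$T_{pp'}$. Since $a_{p'}=-a_p$, formulas~\eqref{eq_kappa} show that their commutators act on $W_1$ and on $V\boxtimes V^*$ by the same scalars. By~(b), every composition factor of~$W_1$ over~$G$ is the tensor product of $V\boxtimes V^*$ with a one-dimensional module. Absorbing the latter into~$B$, we obtain~\eqref{eq_fibre} from Lemma~\ref{lem_pair}.

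Since $G$ has a finite classifying complex, the dimensions of the $P_{I'}$-modules $H_q(G,B\otimes W_1)$ are bounded by a number~$b'$ that does not depend on~$B$. Regard the characters~$\zeta'$ of~$\wedge^3L'$ as characters of~$\wedge^3L$, and define a nonzero element $\Delta'\in\kk[\wedge^3L']$ by $\Delta'(\zeta')=\Delta(\zeta_1\zeta')$. The inductive hypothesis for $I'$, $b'$, and~$\Delta'$ gives $\zeta'$ and~$W'$. Put $\zeta=\zeta_1\zeta'$ and $W=W_1\otimes W'$. In the spectral sequence
$$
H_s\bigl(P_{I'},H_q(G,B\otimes W_1)\otimes W'\bigr)\Longrightarrow H_{s+q}(P_I,B\otimes W),
$$
all terms with $q<d$ or $s<c(I')$ vanish. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propos_planar}]
The ring $R=\kk[P_I/\ker\kappa]$ is Noetherian and is free over its central subring $\Lambda=\kk[\wedge^3L]$. A finite classifying complex of~$P_I$ gives a finite complex~$C$ of finitely generated free right $R$-modules such that $H_*(P_I,A)=H_*(C\otimes_RA)$ for every $R$-module~$A$.

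There is a nonzero $\Delta\in\Lambda$ such that all $H_q(C)[\Delta^{-1}]$ are free over $\Lambda[\Delta^{-1}]$. This is generic freeness, and its usual proof applies, because $R$ is a quotient of a polynomial ring over~$\Lambda$ in finitely many variables that commute up to units. Namely, present a finitely generated module over this ring and fix a monomial order. By Dickson's lemma, there are finitely many relations such that the leading monomial of any relation is a multiple of one of their leading monomials. Once their leading coefficients are inverted, the monomials that are not such multiples form a basis.

We claim that $H_q(C)[\Delta^{-1}]=0$ for $q<c(I)$. Otherwise, let $q<c(I)$ be the least degree in which this fails. Take $\zeta$ and~$W$ from Lemma~\ref{lem_special} for this~$\Delta$ and $b=1$, and let $R_\zeta$ and $C_\zeta$ be the specializations of $R$ and~$C$ at~$\zeta$. By freeness, specialization commutes with homology. So $Q=H_q(C_\zeta)$ is nonzero and the lower homology of~$C_\zeta$ vanishes. Consequently, $H_q(P_I,A)=Q\otimes_{R_\zeta}A$ for every $\zeta$-module~$A$.

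By~(a), $Q$ has a quotient~$V^*$, where $V$ is a finite-dimensional irreducible $\zeta$-module. By~(b), $V$ is a quotient of $B\otimes W$ with $\dim B=1$. Then $H_q(P_I,B\otimes W)$ surjects onto $V^*\otimes_{R_\zeta}V\ne0$, contrary to the choice of~$W$.

Thus $C[\Delta^{-1}]$ is a finite complex of free $R[\Delta^{-1}]$-modules that is exact in degrees less than~$c(I)$. It stays exact in these degrees after tensoring with any $R[\Delta^{-1}]$-module, in particular with any module~$A$ from the proposition.
\end{proof}

\section{Complex of cycles and proof of Theorem~\ref{theorem_vanish}}\label{section_cycles}

We call a multicurve \textit{admissible} if none of its components is separating; the empty multicurve is allowed. Let $v(M)$ be the number of components of the complement of~$M$. If a group~$G$ acts on a surface by mapping classes, $G_M$ denotes the subgroup preserving every component of~$M$ with its orientation. An element of the Torelli group that preserves an admissible multicurve automatically has this property~\cite{Iva92}.

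We use the Cartan--Leray spectral sequence~\cite[Chapter~VII]{Bro82} in the following form.
\begin{itemize}
\item[$(*)$] Let $G$ act cellularly and without rotations on a contractible complex. If $H_q(\Stab_G(\sigma),A)=0$ for all cells~$\sigma$ and all $q<m-\dim\sigma$, then $H_q(G,A)=0$ for $q<m$.
\end{itemize}

\begin{theorem}[Bestvina, Bux, Margalit~\cite{BBM10}]\label{theorem_BBM}
The Torelli group of a closed surface of genus at least~$2$ acts cellularly and without rotations on a contractible complex, the complex of cycles. The cells are indexed equivariantly by certain nonempty oriented admissible multicurves, and the cell indexed by~$M$ has dimension $v(M)-1$.
\end{theorem}

We need a consequence of this theorem for punctured surfaces.

\begin{lem}\label{lem_cut}
Let $S$ be a connected surface of positive genus with $r\ge0$ punctures. Let $G$ act on~$S$ by pure mapping classes, trivially on the homology of the closed surface obtained by filling the punctures. Let $A$ be a $G$-module. Suppose that $H_q(G_M,A)=0$ for all nonempty admissible $M\subset S$ and all $q<m+1-v(M)$. Then $H_q(G,A)=0$ for $q<m$.
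\end{lem}

\begin{proof}
We use induction on~$r$. If the genus is at least~$2$ and $r=0$, apply $(*)$ and Theorem~\ref{theorem_BBM}. If the genus is~$1$ and $r\le1$, then $G$ acts trivially, so $G=G_M$ for any nonseparating curve~$M$.

In the remaining cases, filling one puncture gives a surface~$S'$ of negative Euler characteristic. By induction, it is enough to prove that $H_q(G_{M'},A)=0$ for $q<m+1-v(M')$ and every nonempty admissible $M'\subset S'$. The group~$G_{M'}$ acts without inversions on the tree dual to the preimage of~$M'$ in the universal cover of~$S'$. This tree is a fibre of the forgetful map of curve complexes~\cite{KLS09}. Its vertices are the multicurves $M\subset S$ whose components correspond bijectively to those of~$M'$ when the puncture is filled. Its edges are the multicurves~$M$ in which, instead, one component of~$M'$ is represented by two curves cobounding a once-punctured annulus. All these multicurves are admissible, and their stabilizers are the groups~$G_M$. We have $v(M)=v(M')$ for a vertex and $v(M)=v(M')+1$ for an edge. So $(*)$ applies.
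\end{proof}

Extending~$\kk$ does not affect the vanishing in Theorem~\ref{theorem_vanish}, so we assume that $\kk$ is algebraically closed. Put $\F=\kk(U)$ and $\I_M=(\I_g)_M$. Theorem~\ref{theorem_vanish} is the case $M=\varnothing$ of the next proposition.

\begin{propos}\label{propos_stab}
If $M\subset\Sigma_g$ is admissible, then $H_q(\I_M,\F)=0$ for $q<2g-3-v(M)$.
\end{propos}

\begin{proof}
We use downward induction on the number of components of~$M$. Suppose first that some component~$S$ of $\Sigma_g\setminus M$ has positive genus. For each nonempty admissible $N\subset S$, the multicurve $M\cup N$ is admissible, $(\I_M)_N=\I_{M\cup N}$, and $v(M\cup N)=v(M)+v(N)-1$. So the claim follows from Lemma~\ref{lem_cut} with $G=\I_M$ and $m=2g-3-v(M)$.

Suppose next that $M$ contains a bounding pair $\beta,\beta'$. The element $T_\beta T_{\beta'}^{-1}$ is central in~$\I_M$, and by~\eqref{eq_BP} it acts on~$\F$ by a scalar different from~$1$. Hence $H_*(\I_M,\F)=0$.

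In the remaining case, $M$ contains no bounding pair, and the complement of its open regular neighbourhood consists of planar surfaces $\overline S_{I_1},\ldots,\overline S_{I_v}$, where $v=v(M)$. Partition each~$I_s$ by putting two boundary circles in the same block if they are adjacent to the same component of $\Sigma_g\setminus\overline S_{I_s}$. Every block has at least two elements, since $M$ is admissible. The lattice~$L_s$ of this partition is exactly the image of $H_1(\overline S_{I_s})$ in~$H$. It is isotropic, so $\wedge^3L_s$ embeds in~$U$.

Since there are no bounding pairs, a two-element block can only be the boundary of the annulus around a component of~$M$. So if all blocks of some~$I_s$ have two elements, then $v=1$. As $\sum_s(|I_s|-2)=2g-2$, we obtain
\begin{equation}\label{eq_count}
\sum_{s=1}^vc(I_s)\ge\sum_{s=1}^v\bigl(|I_s|-3\bigr)-1=2g-3-v.
\end{equation}

The group $\Gamma=(\Mod_g)_M$ is a central extension
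$$
1\to\Theta\to\Gamma\to P_{I_1}\times\cdots\times P_{I_v}\to1,
$$
where $\Theta$ is generated by the twists about the components of~$M$. By Shapiro's lemma, $H_*(\I_M,\F)=H_*(\Gamma,A)$ for $A=\F[\Gamma]\otimes_{\F[\I_M]}\F$. The group~$\Gamma$ fixes each~$L_s$ pointwise. So by Lemma~\ref{lem_kappa}, the commutator subgroup of $\Mod(\overline S_{I_s})$ acts on the whole of~$A$ by the scalars $\zeta_s\circ\kappa$. Here $\zeta_s$ is the inclusion $\wedge^3L_s\subseteq U\subset\F^*$ or its inverse character. No nonzero element of $\kk[\wedge^3L_s]$ vanishes at~$\zeta_s$.

Now take homology successively over $\Theta,P_{I_1},\ldots,P_{I_v}$. The mapping classes supported in~$\overline S_{I_s}$ commute with~$\Theta$ and with those supported in the other pieces. Hence the coefficients that occur at the step of~$P_{I_s}$ are again $\zeta_s$-modules. By Proposition~\ref{propos_planar}, this step gives nothing in degrees less than~$c(I_s)$. The Hochschild--Serre spectral sequences show that $H_q(\Gamma,A)=0$ for $q<\sum_sc(I_s)$, and \eqref{eq_count} completes the proof.
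\end{proof}

\section{Proofs of Theorems~\ref{theorem_main} and~\ref{theorem_fg}}\label{section_fg}

Both proofs use the fact that a finitely generated torsion $\Z[U]$-module with an action of~$\G$ is very small.

\begin{lem}\label{lem_support}
Let $A$ be a $\Z[\G]$-module that is finitely generated over~$\Z[U]$. If $A\otimes_{\Z[U]}\Q(U)=0$, then $A\otimes\Q$ is finite-dimensional. If $A\otimes_{\Z[U]}\kk(U)=0$ for every prime field~$\kk$, then $A$ is a finitely generated abelian group.
\end{lem}

\begin{proof}
We use a theorem of Bergman~\cite[Theorem~1]{Ber71}: if a group of automorphisms of~$U$ and all its finite-index subgroups act irreducibly on $U\otimes\Q$, then every nonzero invariant ideal of~$\kk[U]$ has finite codimension. By Zariski density, it applies to every finite-index subgroup of $\Sp(2g,\Z)$.

The group $\Sp(2g,\Z)$ permutes the finitely many minimal primes of the support of~$A$. Let $\mathfrak p$ be one of them, and let $\kk$ be the prime field of the same characteristic as $\Z[U]/\mathfrak p$. Suppose that $A\otimes_{\Z[U]}\kk(U)=0$. By Nakayama's lemma, $\mathfrak p$ is not the kernel of $\Z[U]\to\kk(U)$. So it generates a nonzero prime ideal of~$\kk[U]$, invariant under a subgroup of finite index. By Bergman's theorem, the quotient by this ideal is a finite field extension~$K$ of~$\kk$. A smaller subgroup of finite index acts trivially on~$K$. The kernel of $U\to K^*$ is therefore nonzero and invariant under this subgroup, so it has finite index in~$U$. Thus $\Z[U]/\mathfrak p$ is a finitely generated abelian group.

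The module~$A$ has a finite filtration whose quotients are finitely generated modules over the rings $\Z[U]/\mathfrak p$. This gives the second claim. It also gives the first, since the quotients of positive characteristic vanish after tensoring with~$\Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_main}]
By Theorem~\ref{theorem_Xi} and Lemma~\ref{lem_support}, the image of $\Xi\otimes\Q$ has finite codimension in~$\Q[\E]$. Put $V=\tau(G)$. The set $\E/V$ is infinite, since $U$ acts freely on~$\E$ and $U/V$ is infinite. So the composite
$$
H_{2g-4}(\K_g,\Q)\to\Q[\E]\to\Q[\E/V]
$$
has infinite-dimensional image. This composite factors through $H_{2g-4}(G,\Q)$, by way of the intersection with the hyperelliptic locus in $\Teich_g/G$. The last assertion follows because a finitely presented group has finitely generated~$H_2$.
\end{proof}

The next lemma adapts the argument of~\cite{Gai26a}. That paper shows that a transvection acts unipotently on $H_k(\I_g)$. For~$\K_g$ we replace unipotence by local finiteness over~$\Z[U]$.

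\begin{lem}\label{lem_local}
If $k\le g-2$, then every finitely generated $\Z[\G]$-submodule of $H_k(\K_g)$ is finitely generated over~$\Z[U]$.
\end{lem}

\begin{proof}
Let $\gamma$ be a nonseparating curve of homology class~$x$. Call a module over the subgroup $\langle U,T_\gamma\rangle\subset\G$ \textit{$\gamma$-finite} if each of its elements lies in a finitely generated $\Z[U]$-submodule invariant under~$T_\gamma^{\pm1}$. This property passes to quotients and, since $\Z[U]$ is Noetherian, to submodules. It also passes to extensions. Indeed, lift generators of an invariant finitely generated submodule of the quotient to elements~$w_i$. Then all $T_\gamma^{\pm1}w_i$ lie in $\sum_j\Z[U]w_j+A_0$ for some invariant finitely generated submodule~$A_0$ of the kernel, and this sum is invariant.

Let $\cur_x$ be the complex whose simplices are the multicurves with all components of class~$x$. Minahan~\cite{Min23b} proved that $\widetilde H_i(\cur_x)=0$ for $i\le g-3$. So $H_k^{\K_g}(\cur_x)$ surjects onto $H_k(\K_g)$. The group $\langle U,T_\gamma\rangle$ acts on the spectral sequence
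$$
E^1_{p,q}=\bigoplus_\sigma H_q\bigl(\Stab_{\K_g}(\sigma)\bigr)\Longrightarrow H^{\K_g}_{p+q}(\cur_x),
$$
where $\sigma$ runs over representatives of the $\K_g$-orbits of $p$-simplices. Let $w$ belong to the summand of~$\sigma$, and let $\gamma'$ be a vertex of~$\sigma$. The twist~$T_{\gamma'}$ fixes~$\sigma$ pointwise and centralizes its stabilizer, so it fixes~$w$. Since $T_\gamma T_{\gamma'}^{-1}\in\I_g$, the submodule $\Z[U]w$ is invariant under~$T_\gamma^{\pm1}$. So $E^1$ is $\gamma$-finite, and hence $H_k(\K_g)$ is $\gamma$-finite for every nonseparating~$\gamma$.

By Tavgen's theorem (\cite{Tav91}; see~\cite{Gai26a} for this formulation), $\Sp(2g,\Z)$ is a product of finitely many cyclic subgroups generated by transvections. Hence
$$
\G=U\langle T_{\gamma_m}\rangle\cdots\langle T_{\gamma_1}\rangle
$$
for some nonseparating curves~$\gamma_i$. Given a finitely generated $\Z[U]$-submodule $A_0\subseteq H_k(\K_g)$, choose successively finitely generated $\Z[U]$-submodules $A_i\supseteq A_{i-1}$ invariant under~$T_{\gamma_i}^{\pm1}$. Then $A_m$ contains $\Z[\G]A_0$, and the lemma follows because $\Z[U]$ is Noetherian.
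\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_fg}]
We use induction on $k\le g-2$, so assume that $H_j(\K_g)$ is a finitely generated abelian group for $j<k$.

It is classical that $\Mod_g$ and $\Sp(2g,\Z)$ are of type~$\FP_\infty$; hence so is~$\G$. Recall that if two modules in a short exact sequence are of type~$\FP_\infty$, then so is the third. Any $\Z[\G]$-module that is finitely generated over~$\Z$ is of type~$\FP_\infty$. For a torsion-free module this is seen by tensoring it with a resolution of~$\Z$, and a finite module is a quotient of a torsion-free one of finite rank.

Take a resolution of~$\Z$ by finitely generated free $\Z[\Mod_g]$-modules. Its $\K_g$-coinvariants form a complex~$C$ of finitely generated free $\Z[\G]$-modules with homology $H_*(\K_g)$. Its cycles~$Z_j$ and boundaries~$B_j$ fit into exact sequences
$$
0\to B_j\to Z_j\to H_j(\K_g)\to0,\qquad 0\to Z_{j+1}\to C_{j+1}\to B_j\to0.
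$$
Starting from $Z_0=C_0$, we find that $Z_j$ is of type~$\FP_\infty$ for all $j\le k$. So $H_k(\K_g)$ is finitely generated over~$\Z[\G]$, and hence over~$\Z[U]$ by Lemma~\ref{lem_local}.

Since $g\ge3$, we have $k\le g-2\le2g-5$. For every prime field~$\kk$, the module $H_k(\K_g)\otimes\kk$ embeds in $H_k(\K_g,\kk)$. By Theorem~\ref{theorem_vanish} and~\eqref{eq_Shapiro}, it follows that $H_k(\K_g)\otimes_{\Z[U]}\kk(U)=0$. Lemma~\ref{lem_support} now shows that $H_k(\K_g)$ is a finitely generated abelian group.
\end{proof}

\end{document}
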